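\documentclass[10pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Kb}{\mathbb{K}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\mf}{\mathfrak}
\newcommand{\hil}{\mathrm{d}_{\Omega}}
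\newcommand{\wt}{\widetilde}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Morse elements and higher rank rigidity]{Morse Elements and Higher Rank Rigidity in Convex Projective Geometry and Flag Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove higher rank rigidity for all discrete groups acting cocompactly on a closed convex subset of a properly convex domain. Up to finite index, an infinite group of this kind is acylindrically hyperbolic, has a direct factor $\Zb$, or is a uniform lattice in $\PSL(n,\Rb)$, $\PSL(n,\mathbb{C})$, $\PSL(n,\mathbb{H})$ or $E_{6(-26)}$. The proof rests on a rigidity theorem for limit sets of arbitrary Zariski dense subgroups. The same theorem shows that if the Weyl group of a simple Lie group contains $-1$, then every Zariski dense discrete subgroup either acts minimally on the Furstenberg boundary or is acylindrically hyperbolic.
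\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A closed Riemannian manifold of non-positive curvature contains a closed geodesic that behaves as if the curvature were negative, unless its universal cover is a product or a higher rank symmetric space. This is the rank rigidity theorem of Ballmann \cite{Bal85} and Burns--Spatzier \cite{BS87}. It gives no information about a discrete subgroup $\Gamma$ of a higher rank Lie group, because every geodesic in the symmetric space lies in a flat. These flats may be far from the orbit of $\Gamma$, however. One would like to know whether lattices and products are again the only obstructions to finding hyperbolic directions in $\Gamma$ itself.

Convex projective geometry is a natural place to ask this. A properly convex domain $\Omega\subset\Pb(V)$ carries a Hilbert metric $\hil$, invariant under its group $\Aut(\Omega)$ of projective automorphisms. Islam and Weisman \cite{IW24} describe the hyperbolic directions in $\Omega$ by comparing the Morse property with singular value gaps and with the shape of $\partial\Omega$. When a discrete group acts cocompactly on all of $\Omega$, work of Islam \cite{Isl25} and Zimmer \cite{Zim23} decides when such directions exist: they do unless $\Omega$ is reducible or symmetric of higher rank.

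Groups acting cocompactly on $\Omega$ are very special. The convex cocompact and naive convex cocompact groups of Danciger--Gu\'eritaud--Kassel \cite{DGK17} form much larger classes, which play the role of CAT(0) groups in this subject. Their limit sets can be fractal, and their convex cores need not have any geodesic extension property.

\subsubsection*{Summary of results}

We prove rank rigidity for all naive convex cocompact groups (Theorems \ref{thm:trichotomy} and \ref{thm:irreducible}). The main step uses neither convexity nor cocompactness. It therefore also gives rank rigidity statements for \emph{arbitrary} Zariski dense discrete subgroups of simple Lie groups (Theorems \ref{thm:acyl}, \ref{thm:visible} and \ref{thm:centralizer}), in which the exceptional case is that the limit set is the whole Furstenberg boundary.

\subsection*{Statement of the main results}

An element of a finitely generated group is \emph{Morse} if its powers form a Morse quasi-geodesic. Every finitely generated acylindrically hyperbolic group has a Morse element \cite{Osi16,Sis16}.

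\subsection{Rank rigidity for convex projective actions}

\begin{definition}[\cite{DGK17}]
A \emph{naive convex cocompact triple} $(\Omega,\Cc,\Gamma)$ consists of a properly convex domain $\Omega$, an infinite discrete subgroup $\Gamma\subset\Aut(\Omega)$, and a nonempty closed convex $\Gamma$-invariant subset $\Cc\subset\Omega$ such that $\Cc/\Gamma$ is compact. We then call $\Gamma$ \emph{naive convex cocompact}. The action on $\Omega$ is \emph{convex cocompact} if we can take $\Cc$ to be the convex hull in $\Omega$ of the set $\mathcal{L}\subset\partial\Omega$ of all accumulation points of $\Gamma$-orbits in $\Omega$.
\end{definition}

\begin{theorem}[Section \ref{sec:convex}]\label{thm:trichotomy}
Every naive convex cocompact group has a finite index subgroup $\Gamma_0$ satisfying one of the following:
\begin{enumerate}
\item $\Gamma_0$ is acylindrically hyperbolic;
\item $\Gamma_0\cong\Zb\times\Gamma'$ for some group $\Gamma'$;
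\item $\Gamma_0$ is isomorphic to a uniform lattice in $\PSL(n,\Rb)$, $\PSL(n,\mathbb{C})$ or $\PSL(n,\mathbb{H})$ for some $n\ge3$, or in $E_{6(-26)}$.
\end{enumerate}
\end{theorem}

Products of infinite groups and higher rank symmetric spaces contain no Morse rays. So a single hyperbolic direction forces the existence of a periodic one.

\begin{corollary}
For a naive convex cocompact triple $(\Omega,\Cc,\Gamma)$, the following are equivalent:
\begin{enumerate}
\item the metric space $(\Cc,\hil)$ contains a Morse geodesic ray;
\item $\Gamma$ contains a Morse element;
\item $\Gamma$ is virtually cyclic or virtually acylindrically hyperbolic.
\end{enumerate}
\end{corollary}

For strongly irreducible groups we can identify the action as well as the group. Let $\Kb\in\{\Rb,\mathbb{C},\mathbb{H}\}$ and $n\ge3$, or let $\Kb=\mathbb{O}$ and $n=3$. The positive definite Hermitian matrices define a symmetric domain $\Pc_n(\Kb)\subset\Pb(\Herm_n(\Kb))$. The groups in Theorem \ref{thm:trichotomy}(3) are the identity components $G_n(\Kb)$ of $\Aut(\Pc_n(\Kb))$, so all of the lattices listed there do occur. For $m\ge1$, let $V_m\subset\Sym^m(\Herm_n(\Kb))$ be the span of the tensors $c^m$, where $c$ is positive semidefinite of rank one.

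\begin{theorem}[Section \ref{sec:convex}]\label{thm:irreducible}
Let $(\Omega,\Cc,\Gamma)$ be a naive convex cocompact triple in $\Pb(V)$, and suppose that $\Gamma$ is strongly irreducible. Then one of the following holds:
\begin{enumerate}
\item $\Gamma$ contains a rank one automorphism of the open $1$-neighborhood of $\Cc$, with axis in $\Cc$. In particular, $\Gamma$ is acylindrically hyperbolic.
\item There is an isomorphism $V\cong V_m$ identifying a finite index subgroup of $\Gamma$ with a uniform lattice in some $G_n(\Kb)$.
\end{enumerate}
In the second case, if the action on $\Omega$ is convex cocompact, then $m=1$ and $\Omega=\Pc_n(\Kb)$.
\end{theorem}

\subsection{Rank rigidity for discrete subgroups}

Now let $G$ be a connected noncompact simple Lie group with trivial center, $P$ a minimal parabolic subgroup, and $W$ the restricted Weyl group. A Zariski dense subgroup $\Gamma\subset G$ has a unique minimal set $\Lambda\subset G/P$, its \emph{limit set}.

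We have $-1\in W$ unless the restricted root system has type $A_n$ or $D_{2n+1}$ with $n\ge2$, or type $E_6$. For example, $-1\in W$ for every group of Hermitian type, and for $\mathrm{PSO}(p,q)$ unless $p=q$ is odd.

\begin{theorem}[Section \ref{sec:visible}]\label{thm:acyl}
Suppose that $-1\in W$, and let $\Gamma\subset G$ be discrete and Zariski dense. Then either $\Gamma$ acts minimally on $G/P$, or $\Gamma$ is acylindrically hyperbolic.
\end{theorem}

We do not assume that $\Gamma$ is finitely generated or undistorted. As a sample consequence, every such $\Gamma$ with $\Lambda\ne G/P$ is SQ-universal \cite{DGO17}, in contrast with the normal subgroup theorem for higher rank lattices.

The hyperbolic directions in Theorem \ref{thm:acyl} come from the geometry of the limit set. Distinct limit points of an Anosov subgroup are transverse in a suitable flag manifold. We show that a generic form of this property is automatic.

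\begin{theorem}[Section \ref{sec:visible}]\label{thm:visible}
Suppose that $-1\in W$, and let $\Gamma\subset G$ be Zariski dense with $\Lambda\ne G/P$. Then there is a proper parabolic subgroup $Q\supset P$ such that:
\begin{enumerate}
\item $\Lambda$ is the full preimage of its projection $X\subset G/Q$;
\item the points of $X$ which are transverse to every other point of $X$ form a dense $G_\delta$ subset of $X$.
\end{enumerate}
\end{theorem}

Without any condition on $W$, we obtain an algebraic form of rank rigidity.

\begin{theorem}[Section \ref{sec:weyl}]\label{thm:centralizer}
Let $\Gamma\subset G$ be discrete and Zariski dense, with $\Lambda\ne G/P$. There is an open dense subset of $\Lambda\times\Lambda$ such that every loxodromic $\gamma\in\Gamma$ whose pair of fixed points $(\gamma^+,\gamma^-)$ lies in this subset has virtually cyclic centralizer in $\Gamma$.
\end{theorem}

\begin{remark}\
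\begin{enumerate}[label=(\alph*)]
\item We do not know whether Theorem \ref{thm:acyl} holds when $-1\notin W$, for instance when $G=\PSL(n,\Rb)$ with $n\ge3$. Theorems \ref{thm:trichotomy} and \ref{thm:irreducible} involve no such restriction.
\item One cannot conclude from $\Lambda=G/P$ that $\Gamma$ is a lattice. Dey and Hurtado \cite{DH24} construct infinitely generated discrete subgroups with full limit set in higher rank.
\end{enumerate}
\end{remark}

\subsection{Comparison to previous results}

\subsubsection{Divisible domains}
When $\Cc=\Omega$, Theorem \ref{thm:irreducible} is the rank rigidity theorem of Zimmer \cite{Zim23}, combined with Islam's theorem on acylindrical hyperbolicity \cite{Isl25}. We use Islam's theorem and the flat torus theorem of Islam--Zimmer \cite{IZ21}, but we do not use Zimmer's theorem. In coarse geometry, Dru\c{t}u--Spriano--Zbinden \cite{DSZ26} study a weak form of rank rigidity for groups with suitable path systems. Our concern is to identify the groups that have no Morse element.

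\subsubsection{Rigidity of limit sets}
Kleiner--Leeb \cite{KL06} and Quint \cite{Qui05} proved that a Zariski dense discrete group acting cocompactly on a convex subset of an irreducible higher rank symmetric space is a lattice. In their situation, the limit set contains \emph{every} Weyl chamber of each flat joining two transverse limit points. Our main technical result, Theorem \ref{thm:weyl}, applies as soon as it contains one additional pair of opposite chambers. This is essential here, since the flats of $\Cc$ may have much smaller dimension than those of the symmetric space. Theorem \ref{thm:centralizer} complements the theorem of Prasad--Raghunathan \cite{PR72} that centralizers in a lattice detect the real rank.

\subsection{Comments on the proofs}

Pairs of transverse flags are parameterized by $G/MA$, where $MA$ is the centralizer of a maximal split torus, and $W$ acts on this space on the right. If $\Gamma$ has no hyperbolic directions, then the set of transverse pairs of limit points is invariant under an unexpected element $w\in W$. Seen from a limit point $x$, the set $\Lambda$ then splits as a product of two sets, and the splitting depends algebraically on $x$.

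We take a limit point apart using the splitting at $x$, and reassemble it using the splitting at a nearby point. This produces maps close to the identity which preserve $\Lambda$, and in the limit a rational vector field tangent to $\Lambda$. By Zariski density, such a field forces $\Lambda$ to be a union of fibers over a smaller flag manifold.

The principle that incompatible product structures create continuous symmetries is familiar from the holonomy groups of Kleiner--Leeb \cite{KL06} and from the high entropy method of Einsiedler--Katok \cite{EK03}. To pass from transversality to acylindrical hyperbolicity, we use the projection complexes of Bestvina--Bromberg--Fujiwara \cite{BBF15}. Compare Sun's theorem \cite{Sun19} on convergence groups.

\subsection{Outline of the paper}

Section \ref{sec:prelim} collects background. Section \ref{sec:weyl} contains the rigidity theorem for limit sets and the proof of Theorem \ref{thm:centralizer}. The last two sections are independent of each other. We prove Theorems \ref{thm:acyl} and \ref{thm:visible} in Section \ref{sec:visible}, and Theorems \ref{thm:trichotomy} and \ref{thm:irreducible} in Section \ref{sec:convex}.

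\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Let $G$ be a connected semisimple real Lie group with trivial center and no compact factors. We use the real Zariski topology given by the adjoint representation. Fix a maximal split torus $A=\exp\mf a$, with centralizer $MA$, where $M$ is compact. Fix an open Weyl chamber $\mf a^+$, and let $\Sigma\supset\Sigma^+\supset\Pi$ be the sets of restricted, positive and simple roots. Let $W$ be the Weyl group and $w_0$ its longest element. We use the same letter for an element of $W$ and for a representative in $G$. Let $N$ and $N^-$ be the unipotent groups associated with $\Sigma^+$ and $-\Sigma^+$, and set $P=MAN$, $P^-=MAN^-$ and $\Fc=G/P$.

For $J\subset\Pi$, let $\Sigma_J$ be the set of roots in the span of $J$, and let $W_J$ be the group generated by the reflections in $J$. The subgroups of $G$ containing $P$ are exactly the parabolic subgroups $P_J=PW_JP$, and the subalgebras containing $\mf p$ are exactly their Lie algebras. We write $P_J^-$ for the opposite parabolic subgroup, $L_J=P_J\cap P_J^-$, and $\Fc_J=G/P_J$. For $J\subset I$, the fibers of $\Fc_J\to\Fc_I$ are connected.

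Set $J^*=-w_0J$, so that $w_0P_Jw_0^{-1}=P^-_{J^*}$. When $J=J^*$, a pair of points in $\Fc_J$ is \emph{transverse} if it lies in the $G$-orbit of $(P_J,w_0P_J)$. The points transverse to $w_0P_J$ form the Zariski open cell $N^-P_J/P_J$, which is an affine space.

\subsection{Limit sets}

An element $\gamma\in G$ is \emph{loxodromic} if $\gamma=gme^Hg^{-1}$ with $m\in M$ and $H\in\mf a^+$. We then write $\gamma^+=gP$ and $\gamma^-=gw_0P$. The stabilizer of this pair is $gMAg^{-1}$, and it contains the centralizer of $\gamma$. By the Bruhat decomposition, every point of $\Fc$ has the form $guwP$ with $u\in N^-$ and $w\in W$, and
\begin{equation}\label{eq:bruhat}
\gamma^n\cdot guwP\longrightarrow gwP\qquad(n\to+\infty).
\end{equation}

\begin{fact}[Benoist {\cite[\S3.6]{Ben97}}]\label{fact:benoist}
Let $\Gamma\subset G$ be Zariski dense. There is a nonempty closed $\Gamma$-invariant set $\Lambda\subset\Fc$ which is contained in every other such set. It is Zariski dense, and the pairs $(\gamma^+,\gamma^-)$, for $\gamma\in\Gamma$ loxodromic, form a dense subset of $\Lambda\times\Lambda$.
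\end{fact}

We write $\Lambda_J$ for the image of $\Lambda$ in $\Fc_J$. We need two standard consequences.

\begin{lemma}\label{lem:transitive}
Every nonempty open subset of $\Lambda$ is Zariski dense in $\Fc$. Every nonempty open $\Gamma$-invariant subset of $\Lambda\times\Lambda$ is dense.
\end{lemma}

\begin{proof}
Finitely many translates of a nonempty open subset cover $\Lambda$, and $\Fc$ is irreducible. This gives the first statement. Now let $U_1,U_2,U_1',U_2'\subset\Lambda$ be open and nonempty. Choose a loxodromic $\gamma\in\Gamma$ with $\gamma^+\in U_1'$ and $\gamma^-\in U_2$. Then choose $x\in U_1$ transverse to $\gamma^-$ and $y\in U_2'$ transverse to $\gamma^+$. For large $n$, the pair $(x,\gamma^{-n}y)$ lies in $U_1\times U_2$ and its image under $\gamma^n$ lies in $U_1'\times U_2'$.
\end{proof}

\subsection{A criterion for acylindrical hyperbolicity}

Let $\Gamma$ be a group, and let $H\subset\Gamma$ be an infinite virtually cyclic subgroup of infinite index. Let $Y_0$ be a locally finite Cayley graph of $H$. The group $\Gamma$ permutes the family $\mathbf{Y}$ of disjoint copies $gY_0$, indexed by the cosets $gH$.

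\begin{fact}\label{fact:bbf}
Suppose we are given nonempty sets $\rho_Y(Y')\subset Y$, for distinct $Y,Y'\in\mathbf{Y}$, in a $\Gamma$-equivariant way. Put $d_Y(Y',Y'')=\diam(\rho_Y(Y')\cup\rho_Y(Y''))$. Assume there is a constant $\theta$ such that:
\begin{enumerate}[label=\textup{(P\arabic*)},start=0]
\item $\diam\rho_Y(Y')\le\theta$ for all distinct $Y,Y'$;
\item $\min\{d_Y(Y',Y''),d_{Y'}(Y,Y'')\}\le\theta$ for all distinct $Y,Y',Y''$;
\item for all distinct $Y',Y''$, only finitely many $Y$ satisfy $d_Y(Y',Y'')>\theta$.
\end{enumerate}
Then $\Gamma$ is acylindrically hyperbolic. If $\Gamma$ is finitely generated, then the infinite order elements of $H$ are Morse.
\end{fact}

Indeed, by \cite[Theorems A and B]{BBF15}, $\Gamma$ acts on a hyperbolic space in which the graphs $Y$ are isometrically embedded and have uniformly bounded projections to one another. So $H$ is hyperbolically embedded in $\Gamma$ by \cite[Theorem 4.42]{DGO17}. The two conclusions then follow from \cite[Theorem 1.2]{Osi16} and \cite{Sis16}.

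\subsection{Properly convex domains}

Let $\Omega\subset\Pb(V)$ be a properly convex domain, and let $\wt\Omega\subset V$ be an open convex cone over it. We lift $\Aut(\Omega)$ to the group of linear maps of determinant $\pm1$ preserving $\wt\Omega$. Write $x\le y$ if $y-x$ lies in the closure of $\wt\Omega$. The \emph{open face} $F_\Omega(x)$ of $x\in\overline\Omega$ is the union of $\{x\}$ and all open segments in $\overline\Omega$ containing $x$. We use the following elementary properties without further comment.
\begin{itemize}
\item Two points $[x],[y]\in\overline\Omega$ lie in the same open face if and only if $c^{-1}x\le y\le cx$ for some $c\ge1$. For points of $\Omega$, these inequalities give $\hil([x],[y])\le\log c$. A supporting hyperplane that meets an open face contains it.
\item Metric neighborhoods of convex sets are convex. If two convergent sequences in $\Omega$ stay at bounded distance, then their limits lie in the same open face.
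\item For fixed $y\in\wt\Omega$, the norms $\norm{T}$ and $\norm{Ty}$ are uniformly comparable as $T$ ranges over the linear maps sending the closure of $\wt\Omega$ into itself.
\end{itemize}

A naive convex cocompact group is finitely generated, by the \v{S}varc--Milnor lemma.

\begin{fact}[Islam--Zimmer \cite{IZ21}]\label{fact:flat}
Let $(\Omega,\Cc,\Gamma)$ be a naive convex cocompact triple.
\begin{enumerate}
\item Every maximal abelian subgroup $Z\subset\Gamma$ acts cocompactly on a properly embedded simplex $S\subset\Cc$ and fixes its vertices. Moreover, $Z$ is virtually $\Zb^{\dim S}$.
\item For every $x\in\overline\Cc\cap\partial\Omega$, there is a limit $T\in\Pb(\mathrm{End}(V))$ of elements of $\Gamma$ such that $\Pb(\ker T)\cap\Omega=\emptyset$ and $T(\Omega)=F_\Omega(x)$.
\end{enumerate}
\end{fact}

An \emph{axis} of $\gamma\in\Aut(\Omega)$ is a projective line $(a,b)\subset\Omega$, with $a,b\in\partial\Omega$, along which $\gamma$ translates nontrivially. It \emph{lies in a half triangle} if $[a,x]\cup[x,b]\subset\partial\Omega$ for some $x$. We call $\gamma$ a \emph{rank one automorphism} if it has an axis and none of its axes lies in a half triangle.

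\begin{fact}[Islam \cite{Isl25}]\label{fact:islam}
A discrete subgroup of $\Aut(\Omega)$ containing a rank one automorphism is virtually cyclic or acylindrically hyperbolic.
\end{fact}

\section{Weyl symmetries of limit sets}\label{sec:weyl}

Our goal in this section is to restrict the elements of $W$ that can preserve the set of transverse pairs of limit points. Throughout, $G$ is semisimple and $\Gamma\subset G$ is Zariski dense. We do not assume that $\Gamma$ is discrete.

The stabilizer of $\{g\in G:gP\in\Lambda\}$ under right multiplication contains $P$. So it equals $P_J$ for a subset $J=J(\Gamma)\subset\Pi$, which we fix for the rest of the section. In other words, $J$ is the largest subset such that $\Lambda$ is a union of fibers of
\[
\pi:\Fc\to\Fc_J.
\]
In particular, $\Lambda=\Fc$ if and only if $J=\Pi$. Define
\[
E=\{g\in G: gP\in\Lambda\text{ and }gw_0P\in\Lambda\},\qquad W_\Gamma=\{w\in W:Ew=E\}.
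\]
The set $E$ is right $MA$-invariant, so $W_\Gamma$ is a well-defined subgroup of $W$. It contains $w_0$. If $G_i$ is a simple factor of $G$, we write $w_i$ for the component of $w\in W$ in the Weyl group of $G_i$, regarded as a subgroup of $W$.

\begin{theorem}\label{thm:weyl}
Let $w\in W_\Gamma$, and let $G_i$ be a simple factor of $G$. Then $w_i\in W_J$ or $(ww_0)_i\in W_J$.
\end{theorem}

\subsection{Vector fields tangent to the limit set}

We say that a rational vector field on $\Fc_J$ is \emph{tangent to $\Lambda_J$} if, on some nonempty Zariski open set where it is defined, its local flow preserves $\Lambda_J$ in both time directions.

\begin{lemma}\label{lem:no_fields}
The only rational vector field tangent to $\Lambda_J$ is zero.
\end{lemma}

\begin{proof}
Let $\mathcal{V}$ be the set of these fields. It is $\Gamma$-invariant, and it is stable under multiplication by rational functions. It is also stable under sums and Lie brackets. Indeed, $\Lambda_J$ is closed, and the local flows of $\xi+\xi'$ and $[\xi,\xi']$ are limits of compositions of the local flows of $\pm\xi$ and $\pm\xi'$.

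Suppose that $\mathcal{V}\ne0$. A basis of $\mathcal{V}$ over the field of rational functions spans a nonzero involutive distribution $\mathcal{D}$ on a Zariski open set $O$. We shrink $O$ so that the local flows of the basis fields in $O$ preserve $\Lambda_J$. The equation $g_*\mathcal{D}_z=\mathcal{D}_{gz}$ is algebraic in $(g,z)$, and it holds for $g\in\Gamma$. So it holds for all $g\in G$, and $\mathcal{D}$ extends to a $G$-invariant involutive distribution on $\Fc_J$. Such a distribution corresponds to a subalgebra strictly containing $\mf p_J$. Hence its leaves are the fibers of $\Fc_J\to\Fc_I$, for some $I\supsetneq J$.

Each point of $\Lambda_J\cap O$ therefore has a neighborhood in its fiber which is contained in $\Lambda_J$. The set $\Lambda_J\cap O$ is nonempty, so by minimality its $\Gamma$-translates cover $\Lambda_J$. Thus $\Lambda_J$ meets every fiber in an open and closed subset. The fibers are connected, so $\Lambda$ is a union of fibers of $\Fc\to\Fc_I$. This contradicts the definition of $J$.
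\end{proof}

\subsection{Product structures on the limit set}

Fix $w\in W_\Gamma$, and set
\[
N_1=N\cap wNw^{-1},\qquad N_2=N\cap wN^-w^{-1}.
\]
These groups are normalized by $MA$, and multiplication $N_1\times N_2\to N$ is an isomorphism of varieties. So every left coset of $N_1$ in $N$ meets every left coset of $N_2$ in exactly one point.

\begin{definition}
Let $x=gP$, and let $a=gn_aw_0P$ and $b=gn_bw_0P$ be transverse to $x$, where $n_a,n_b\in N$. We define
\[
m_x(a,b)=gnw_0P,\qquad\text{where }\{n\}=n_aN_1\cap n_bN_2.
\]
\end{definition}

This does not depend on the choice of $g$. The map $(x,a,b)\mapsto m_x(a,b)$ is $G$-equivariant, and it is a regular algebraic map on its domain, since locally $g$ can be chosen to depend polynomially on $x$. The definition gives
\begin{equation}\label{eq:band}
m_x(a,a)=a,\qquad m_x\big(m_x(a,b),m_x(c,d)\big)=m_x(a,d).
\end{equation}

\begin{lemma}\label{lem:closed}
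If $x,a,b\in\Lambda$ and $a,b$ are transverse to $x$, then $m_x(a,b)\in\Lambda$.
\end{lemma}

\begin{proof}
We have $gn_a,gn_b\in E$, and so $gn_aw,gn_bw\in E$. Since $N_1$ fixes $wP$ and $N_2$ fixes $ww_0P$,
\[
gnwP=gn_awP\in\Lambda,\qquad gnww_0P=gn_bww_0P\in\Lambda.
\]
Thus $gnw\in E$. It follows that $gn\in E$, and so $gnw_0P\in\Lambda$.
\end{proof}

\subsection{The key lemma}

We now compare the product structures at different points.

\begin{lemma}\label{lem:key}
For all $x,x'\in\Fc$ and all $a,b$ transverse to both of them,
\[
\pi m_{x'}(a,b)=\pi m_x(a,b).
\]
\end{lemma}

\begin{proof}
By equivariance we may fix $x\in\Lambda$. Let $\mathcal{A}\subset\Fc$ be the cell of points transverse to $x$. Both $\mathcal{A}$ and $\mathcal{A}_J=\pi(\mathcal{A})$ are affine spaces. In suitable polynomial coordinates, $\pi:\mathcal{A}\to\mathcal{A}_J$ is the projection of a product onto a factor. Use these coordinates to regard $\mathcal{A}_J$ as a vector space, let $x'$ vary in an affine cell containing $x$, and set
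\[
\Delta(x',a,b)=\pi m_{x'}(a,b)-\pi m_x(a,b).
\]
This rational map is regular, and equal to zero, at every point of $\{x\}\times\mathcal{A}^2$. So $\Delta=Q/D$, where $Q$ is a vector-valued polynomial and $D$ is a polynomial with $D(x,\cdot,\cdot)\ne0$. By continuity it suffices to prove that $Q=0$. We assume that $Q\ne0$, and construct a nonzero vector field tangent to $\Lambda_J$.

\smallskip
\emph{Step 1: the leading term of $\Delta$.} By Lemma \ref{lem:transitive}, there are points $x_n\in\Lambda$ converging to $x$ with $Q(x_n,\cdot,\cdot)\ne0$. These polynomials lie in a fixed finite-dimensional space, and their norms $\eps_n$ tend to zero. After passing to a subsequence, $\eps_n^{-1}Q(x_n,\cdot,\cdot)$ converges to a nonzero polynomial $Q_\infty$. Let $O\subset\mathcal{A}^2$ be the set where $D(x,\cdot,\cdot)\ne0$, and put $\delta=Q_\infty/D(x,\cdot,\cdot)$. Then
\begin{equation}\label{eq:leading}
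\Delta(x_n,a,b)=\eps_n\delta(a,b)+o(\eps_n),
\end{equation}
uniformly on compact subsets of $O$.

\smallskip
\emph{Step 2: the vector field.} Since $\Lambda\times\Lambda$ is Zariski dense, we can choose $a_0,b_0\in\Lambda$ with $(a_0,b_0)\in O$ and $\delta(a_0,b_0)\ne0$. Put
\[
y_0=m_x(b_0,a_0),\qquad y_1=m_x(a_0,b_0).
\]
Then $y_0\in\Lambda$ by Lemma \ref{lem:closed}. Choose a polynomial section $s:\mathcal{A}_J\to\mathcal{A}$ of $\pi$ whose image contains $y_1$. For $z\in\mathcal{A}_J$, define
\[
a(z)=m_x(s(z),y_0),\qquad b(z)=m_x(y_0,s(z)),\qquad \xi(z)=\delta(a(z),b(z)).
\]
Thus $\xi$ is a rational vector field on the Zariski open set $O'=\{z:(a(z),b(z))\in O\}$. At $z=\pi(y_1)$, equation \eqref{eq:band} gives $(a(z),b(z))=(a_0,b_0)$. So $O'$ is nonempty and $\xi\ne0$.

\smallskip
\emph{Step 3: tangency.} Define $a_n(z)$ and $b_n(z)$ by the same formulas as $a(z)$ and $b(z)$, with $m_{x_n}$ in place of $m_x$. On each compact set these maps are defined for large $n$, and they converge uniformly to $a(z)$ and $b(z)$. By \eqref{eq:band},
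\[
\pi m_x(a(z),b(z))=z=\pi m_{x_n}(a_n(z),b_n(z)).
\]
Combining this with \eqref{eq:leading}, we obtain
\begin{align*}
\phi_n^+(z)&:=\pi m_{x_n}(a(z),b(z))=z+\eps_n\xi(z)+o(\eps_n),\\
\phi_n^-(z)&:=\pi m_{x}(a_n(z),b_n(z))=z-\eps_n\xi(z)+o(\eps_n),
\end{align*}
uniformly on compact subsets of $O'$. By the convergence of Euler's method, the $\lfloor t/\eps_n\rfloor$-th iterate of $\phi_n^\pm$ converges locally to the time $t$ flow of $\pm\xi$, for small $t>0$.

If $z\in\Lambda_J$, then $s(z)\in\Lambda$ by the definition of $J$. So $\phi_n^\pm(z)\in\Lambda_J$ by Lemma \ref{lem:closed}. Since $\Lambda_J$ is closed, $\xi$ is tangent to $\Lambda_J$. This contradicts Lemma \ref{lem:no_fields}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:weyl}}

Let $y=w_0P$. The tangent space to $\Fc_J$ at $\pi(y)$ is $\mf g/\mf q$, where $\mf q$ is the Lie algebra of $P^-_{J^*}$. Consider the maps
\[
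a\mapsto\pi m_P(a,y),\qquad b\mapsto\pi m_P(y,b),
\]
defined near $y$. The images of their derivatives at $y$ are $(\mf n_2+\mf q)/\mf q$ and $(\mf n_1+\mf q)/\mf q$ respectively. The group $P^-$ fixes $y$, and for $p\in P^-$ and $a$ near $y$, Lemma \ref{lem:key} gives
\[
\pi m_P(pa,y)=\pi m_{pP}(pa,py)=p\,\pi m_P(a,y).
\]
The same holds for the second map. Hence $\mf n_1+\mf q$ and $\mf n_2+\mf q$ are both $\mf p^-$-submodules of $\mf g$.

Let $\beta$ be the highest root of the simple factor $\mf g_i$. The root space $\mf g_\beta$ is annihilated by $\mf n$. So the $\mf p^-$-submodule it generates is an ideal, and therefore equals $\mf g_i$. Now $\mf g_\beta$ lies in $\mf n_1$ or in $\mf n_2$.

Suppose that $\mf g_\beta\subset\mf n_1$. Then $\mf g_i\subset\mf n_1+\mf q$. All of these subspaces are sums of full weight spaces of $\mf a$, so $\mf n_2\cap\mf g_i\subset\mf q$. This says that every positive root made negative by $w_i^{-1}$ belongs to $\Sigma_{J^*}$, which means that $w_i\in W_{J^*}$. Replacing $w$ by $ww_0$ exchanges $\mf n_1$ and $\mf n_2$. So if $\mf g_\beta\subset\mf n_2$, then $(ww_0)_i\in W_{J^*}$.

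This proves the theorem with $J^*$ in place of $J$. To finish, apply this conclusion to $w_0ww_0\in W_\Gamma$ and conjugate by $w_0$. \qed

\subsection{Generic elements and their centralizers}

For each $w\in W$, consider the set of pairs $(gP,gw_0P)$ such that $g\in E$ and $gwP\in\Lambda$. It is $\Gamma$-invariant, and closed in the space of transverse pairs of limit points. By Lemma \ref{lem:transitive}, it is either this whole space or nowhere dense.

\begin{definition}
An element $g\in E$ is \emph{generic} if, for every $w\in W$,
\[
gwP\in\Lambda\quad\Longrightarrow\quad g'wP\in\Lambda\text{ for all }g'\in E.
\]
A loxodromic element $\gamma\in\Gamma$ is \emph{generic} if $(\gamma^+,\gamma^-)=(gP,gw_0P)$ for a generic $g$.
\end{definition}

The pairs $(gP,gw_0P)$ with $g$ generic form an open dense subset of $\Lambda\times\Lambda$. So generic loxodromic elements exist, by Fact \ref{fact:benoist}. If $g$ is generic and $gw\in E$, then $Ew\subset E$. Since $w$ has finite order, this gives $w\in W_\Gamma$.

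\begin{proposition}\label{prop:rank}
Let $\gamma\in\Gamma$ be a generic loxodromic element, with $(\gamma^+,\gamma^-)=(gP,gw_0P)$. Let $\mf b\subset\mf a$ be the span of the vectors $H$ such that $gme^Hg^{-1}\in\Gamma$ for some $m\in M$. Let $G_i$ be a simple factor, with Cartan subspace $\mf a_i$ and simple roots $\Pi_i$. If the projection of $\mf b$ to $\mf a_i$ has dimension at least two, then $\Pi_i\subset J$.
\end{proposition}

\begin{proof}
The vectors $H$ in the statement form a cocompact subgroup of $\mf b$. So every open chamber $w\mf a^+$ that meets $\mf b$ contains one of them. The corresponding element of $\Gamma$ is loxodromic, with attracting and repelling points $gwP$ and $gww_0P$. Hence $gw\in E$, and so $w\in W_\Gamma$.

Suppose that $\Pi_i\not\subset J$. Let $\mf c\subset\mf a_i$ be the closed cone on which all positive roots of $G_i$ outside $\Sigma_J$ are nonnegative. These roots span the dual of $\mf a_i$, because the Dynkin diagram of $G_i$ is connected. So $\mf c\cap-\mf c=\{0\}$. The cone $\mf c$ is $W_J$-invariant and contains the positive chamber of $\mf a_i$. By Theorem \ref{thm:weyl}, every regular vector in $\mf b$ therefore projects into $\mf c\cup-\mf c$.

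Since $\gamma$ is loxodromic, regular vectors are dense in $\mf b$. So the whole projection of $\mf b$ lies in $\mf c\cup-\mf c$. It is then disconnected by the origin, and has dimension one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:centralizer}]
Here $G$ is simple and $J\ne\Pi$. So $\dim\mf b=1$ for every generic loxodromic $\gamma$. The group $\Gamma\cap gMAg^{-1}$ is then a discrete subgroup of the product of a compact group and a line. It is thus virtually cyclic, and it contains the centralizer of $\gamma$.
\end{proof}

\section{Elements with visible fixed points are Morse}\label{sec:visible}

In this section we prove Theorems \ref{thm:acyl} and \ref{thm:visible}. We assume that $G$ is simple and that $\Gamma$ is Zariski dense. Fix a proper subset $J\subset\Pi$ with $J=J^*$, and write $X=\Lambda_J$.

\begin{definition}
A point of $X$ is \emph{visible} if it is transverse to every other point of $X$.
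\end{definition}

This is the flag manifold counterpart of a $C^1$ boundary point of a convex domain which lies in no boundary segment. By \cite[Section 3]{IW24}, endpoints of Morse rays in a Hilbert geometry have these properties. Here we argue in the other direction.

\begin{proposition}\label{prop:morse}
Suppose that $\Gamma$ is discrete, and that $\gamma\in\Gamma$ is a loxodromic element such that the images $p^\pm\in X$ of $\gamma^\pm$ are visible. Then $\Gamma$ is acylindrically hyperbolic. If $\Gamma$ is finitely generated, then $\gamma$ is Morse.
\end{proposition}

We first explain how the two theorems follow.

\begin{proof}[Proof of Theorems \ref{thm:acyl} and \ref{thm:visible}]
Suppose that $\Lambda\ne\Fc$, and take $J=J(\Gamma)\ne\Pi$ and $Q=P_J$. Since $w_0=-1$, we have $J=J^*$. Part (1) of Theorem \ref{thm:visible} holds by the definition of $J$.

Let $\gamma$ be a generic loxodromic element, with $(\gamma^+,\gamma^-)=(gP,gw_0P)$. Take any $\zeta\in\Lambda$, and write $\zeta=guwP$ with $u\in N^-$. By \eqref{eq:bruhat} we have $gwP\in\Lambda$, and so $EwP\subset\Lambda$. Since $w_0$ is central in $W$, we also have
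\[
Eww_0P=Ew_0wP=EwP\subset\Lambda.
\]
Thus $w\in W_\Gamma$, and Theorem \ref{thm:weyl} gives $w\in W_J\cup w_0W_J$. If $w\in W_J$, then the image of $\zeta$ in $X$ is transverse to $p^-$. If $w\in w_0W_J$, then this image equals $p^-$. So $p^-$ is visible. The element $\gamma^{-1}$ is also generic, so $p^+$ is visible too.

Theorem \ref{thm:acyl} now follows from Proposition \ref{prop:morse}. The set of visible points is nonempty and $\Gamma$-invariant, so it is dense in $X$. It is a $G_\delta$, because for each $k$ the set of $x\in X$ which fail to be transverse to some point of $X$ at distance at least $1/k$ from $x$ is closed.
\end{proof}

For the rest of the section, $\Gamma$ and $\gamma$ are as in Proposition \ref{prop:morse}.

\subsection{Convergence at visible points}

The action of $\Gamma$ on $X$ need not be a convergence action. The next lemma provides a substitute.

\begin{lemma}\label{lem:convergence}
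Every sequence of distinct elements of $\Gamma$ has a subsequence $\{h_n\}$ satisfying one of the following:
\begin{enumerate}[label=\textup{(\alph*)}]
\item There are $a^\pm\in X$ such that $h_n^{\pm1}\to a^\pm$ locally uniformly on the set of points transverse to $a^\mp$.
\item The maps $h_n$ converge locally uniformly on an open subset of $\Fc_J$ containing every visible point, and no two values of the limit map are transverse.
\end{enumerate}
In particular, suppose that $x,y$ are visible and that $(h_nx,h_ny)$ converges to a transverse pair $(u,v)$. Then \textup{(a)} holds, and $(a^-,a^+)$ is $(x,v)$ or $(y,u)$.
\end{lemma}

\begin{proof}
By the Cartan decomposition, after passing to a subsequence we can write $h_n=k_ne^{H_n}l_n$ with the following properties. The sequences $k_n$ and $l_n$ converge in $G$, to $k$ and $l$. For some proper subset $I\subset\Pi$, we have $\alpha(H_n)=0$ for $\alpha\in I$ and $\alpha(H_n)\to\infty$ for $\alpha\in\Pi\setminus I$.

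The elements $e^{H_n}$ centralize $L_I$ and contract the unipotent radical of $P_I^-$. So $h_n$ converges locally uniformly on the open set $O=l^{-1}P_I^-P_J/P_J$ to an algebraic map onto
\[
B^+=kL_IP_J/P_J.
\]
In the same way, $h_n^{-1}$ converges on $kP_Iw_0P_J/P_J$ to an algebraic map onto
\[
B^-=l^{-1}L_Iw_0P_J/P_J.
\]
Both limit maps send points of $X$ to $X$. Every point transverse to some point of $B^-$ lies in $O$, and the symmetric statement holds for $B^+$.

If $I\subset J$, then $B^+$ and $B^-$ are single points, and (a) holds. Otherwise $B^-$ is not a point. As $X$ is Zariski dense, $B^-$ then contains at least two points of $X$. Every visible point is transverse to one of them, and so lies in $O$. If two points of $B^+$ were transverse, then the Bruhat decomposition would give an element of $W_I\cap w_0W_J$. This is impossible: since $I$ and $J$ are proper, elements of $W_I$ send the highest root to a positive root, while elements of $w_0W_J$ send it to a negative root. So (b) holds.

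Under the hypothesis of the last statement, (b) cannot hold. In case (a), every visible point other than $a^-$ is sent to $a^+$ in the limit. The statement follows because $u\ne v$.
\end{proof}

Since $p^\pm$ are visible, $\gamma^{\pm n}\to p^\pm$ uniformly on compact subsets of $X\setminus\{p^\mp\}$. Hence $\langle\gamma\rangle$ acts properly and cocompactly on the nonempty set $X_0=X\setminus\{p^+,p^-\}$.

\begin{lemma}\label{lem:discrete}
If $h_n\in\Gamma$ and $(h_np^+,h_np^-)$ converges to a transverse pair $(u,v)$, then the elements $h_n$ lie in finitely many cosets $h\langle\gamma\rangle$.
\end{lemma}

\begin{proof}
If not, we may assume that the cosets are pairwise distinct. Fix $z\in X_0$ and an open neighborhood $U$ of $v$ whose closure does not contain $u$. For large $n$, the point $h_n\gamma^jz$ lies in $U$ when $j$ is very negative, and outside $U$ when $j$ is very positive. After multiplying $h_n$ on the right by a power of $\gamma$, we may thus assume that $h_nz\in U$ and $h_n\gamma z\notin U$.

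Apply Lemma \ref{lem:convergence}. Case (a) holds, with $a^-\in\{p^+,p^-\}$ and $a^+\in\{u,v\}$. Both $z$ and $\gamma z$ are transverse to $a^-$, so $a^+\in\partial U$. But $\partial U$ contains neither $u$ nor $v$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:morse}}

Let $H\subset\Gamma$ be the stabilizer of the set $\{p^+,p^-\}$. By Lemma \ref{lem:discrete}, $H$ contains $\langle\gamma\rangle$ with finite index. It has infinite index in $\Gamma$ by Zariski density. Define $Y_0$ and $\mathbf{Y}$ as in Fact \ref{fact:bbf}, and call $gp^\pm$ the \emph{endpoints} of $gY_0$. All endpoints are visible.

Distinct elements of $\mathbf{Y}$ have no common endpoint. Indeed, suppose that $Y$ shares exactly one endpoint with $Y_0$. Then the pairs of endpoints of $\gamma^jY$ are distinct and accumulate at $\{p^+,p^-\}$, contrary to Lemma \ref{lem:discrete}.

Fix a compact set $K\subset X_0$ with $HK=X_0$. For $x\in X_0$, let
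\[
\rho(x)=\{h\in H:x\in hK\}\subset Y_0.
\]
This assignment is $H$-equivariant, and its values have uniformly bounded diameter. A subset of $X_0$ has bounded image if and only if it is relatively compact. The dynamics of $\gamma$ also gives the following:
\begin{itemize}
\item[$(*)$] Given neighborhoods $U^\pm$ of $p^\pm$, if $\rho(x)$ and $\rho(y)$ are sufficiently far apart, then some power of $\gamma$ moves one of $x,y$ into $U^+$ and the other into $U^-$.
\end{itemize}
For $Y=gY_0$ and $Y'\ne Y$, let $\rho_Y(Y')$ be the union of the sets $g\rho(g^{-1}x)$ over the two endpoints $x$ of $Y'$. We verify the hypotheses of Fact \ref{fact:bbf}.

By Lemma \ref{lem:discrete}, we can fix compact neighborhoods $U^\pm$ of $p^\pm$ in $X$ with two properties: every pair in $U^+\times U^-$ is transverse, and $Y_0$ is the only element of $\mathbf{Y}$ with an endpoint in each of $U^+$ and $U^-$. Together with $(*)$, this proves (P0).

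\smallskip
\emph{Proof of \textup{(P1)}.} Suppose that (P1) fails for every $\theta$. By equivariance and (P0), there are $h_n\in\Gamma\setminus H$ and points $x_n\in X_0\cap h_nX_0$ such that the distance from $\rho(x_n)$ to $\rho_{Y_0}(h_nY_0)$ tends to infinity, and so does the distance from $\rho(h_n^{-1}x_n)$ to $\rho_{Y_0}(h_n^{-1}Y_0)$. We are free to replace $(h_n,x_n)$ with $(\gamma^{i}h_n\gamma^{j},\gamma^ix_n)$. By (P0), we may therefore assume that the four points $h_np^\pm$ and $h_n^{-1}p^\pm$ lie in a fixed compact set $K'\subset X_0$. After passing to a subsequence,
\[
x_n\to q,\qquad h_n^{-1}x_n\to q',\qquad\text{with } q,q'\in\{p^+,p^-\}.
\]

No subsequence of $\{h_n\}$ converges uniformly near $q'$, since this would give $h_nq'\to q\notin K'$. So we may assume that the $h_n$ are distinct, and that case (a) of Lemma \ref{lem:convergence} holds with $a^-=q'$. At least one point $p\in\{p^+,p^-\}$ differs from $a^+$, and so is transverse to it. Then $h_n^{-1}p\to q'\notin K'$, a contradiction.

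\smallskip
\emph{Proof of \textup{(P2)}.} Take $\theta$ large compared with the constants in (P0) and in $(*)$, for our fixed $U^\pm$. Let $x$ and $y$ be endpoints of $Y'$ and $Y''$ respectively. Suppose that $d_{Y_n}(Y',Y'')>\theta$ for infinitely many distinct $Y_n$, $n\ge1$. By $(*)$, we can choose $h_n\in\Gamma$ with $h_nY_n=Y_0$ so that one of $h_nx,h_ny$ lies in $U^+$ and the other lies in $U^-$. Pass to a subsequence so that $(h_nx,h_ny)\to(u,v)$. This pair is transverse.

By Lemma \ref{lem:convergence}, after exchanging the roles of $Y'$ and $Y''$ if necessary, case (a) holds with $a^-=x$ and $a^+=v$. Let $x'$ be the other endpoint of $Y'$. Then $h_nx'\to v$. By Lemma \ref{lem:discrete}, the pair $(h_nx,h_nx')$ is eventually equal to $(u,v)$. The choice of $U^\pm$ now gives $h_nY'=Y_0$. So $Y_n=Y'$ for large $n$, a contradiction.

The proposition follows from Fact \ref{fact:bbf}. \qed

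\section{Higher rank rigidity for convex projective actions}\label{sec:convex}

We now prove Theorems \ref{thm:trichotomy} and \ref{thm:irreducible}. The condition $-1\in W$ is not needed here, because cocompactness lets us detect rank one automorphisms by their centralizers. The following standard observation provides the link.

\begin{lemma}\label{lem:displacement}
Let $(\Omega,\Cc,\Gamma)$ be a naive convex cocompact triple, and let $F\subset\Gamma$ be finite. Suppose that $y_n\in\Cc$ and that $\hil(y_n,sy_n)$ is bounded for each $s\in F$. Then a subsequence of $\{y_n\}$ stays within bounded distance of an orbit of the centralizer of $F$ in $\Gamma$.
\end{lemma}

\begin{proof}
Choose $g_n\in\Gamma$ so that $g_n^{-1}y_n$ is bounded. By properness, the elements $g_n^{-1}sg_n$ range over a finite set. Along a subsequence they are independent of $n$, for every $s\in F$. Then $g_ng_1^{-1}$ centralizes $F$.
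\end{proof}

\subsection{Reduction to the irreducible case}

We write $\Omega_R$ and $\Cc_R$ for the open and closed $R$-neighborhoods of $\Cc$ in $\Omega$. Both are convex, and $\Gamma$ acts cocompactly on $\Cc_R$. The next argument follows ideas of Vey \cite{Vey70} and Danciger--Gu\'eritaud--Kassel \cite{DGK17}.

\begin{lemma}\label{lem:reduction}
Let $(\Omega,\Cc,\Gamma)$ be a naive convex cocompact triple in $\Pb(V)$, where $\Gamma$ is torsion-free and has trivial center. Then $V$ has an irreducible subquotient $V''$ such that $\Gamma\to\PGL(V'')$ is injective with naive convex cocompact image.
\end{lemma}

\begin{proof}
We use induction on $\dim V$. Let $V'$ be a nonzero proper invariant subspace. There are three cases.

Suppose first that $\Pb(V')$ meets $\Omega$, and hence meets some $\Cc_R$. Then $\Gamma$ acts properly on $\Omega\cap\Pb(V')$ and cocompactly on $\Cc_R\cap\Pb(V')$. So we may replace $V$ with $V'$.

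Suppose next that $\Pb(V')$ misses $\Omega$ but meets $\overline{\Cc_1}$. Let $[x]$ be a point in the relative interior of the invariant convex set $\Pb(V')\cap\overline{\Cc_1}$, and let $[y]\in\Cc_1$. For each $s\in\Gamma$, the points $[sx]$ and $[x]$ lie in the same open face. So there is a constant $c=c(s)$ such that
\[
c^{-1}(y+nx)\le s(y+nx)\le c(y+nx)\qquad\text{for all }n\ge0.
\]
Apply Lemma \ref{lem:displacement} in $\Cc_1$, with $F$ a finite generating set. Since the center is trivial, a subsequence of $[y+nx]$ is bounded in $\Omega$. This is absurd, since the sequence converges to $[x]\in\partial\Omega$.

Finally, suppose that $\Pb(V')$ misses $\overline{\Cc_1}$. The quotient map $q:V\to V/V'$ then changes norms by a bounded factor on the closure of the cone over $\Omega_1$. Hence $q(\Omega_1)$ is a properly convex domain. Moreover, the operator norms of an element of $\Gamma$ on $V$ and on $V/V'$ are uniformly comparable. Since $\norm{h}\norm{h^{-1}}$ is a proper function on $\Gamma$, the map $\Gamma\to\PGL(V/V')$ is injective with discrete image. The convex set $q(\Cc)$ is the $\Gamma$-orbit of a compact set, so it is closed in $q(\Omega_1)$. We may therefore replace $V$ with $V/V'$.
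\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trichotomy}, assuming Theorem \ref{thm:irreducible}]
By Selberg's lemma, we may pass to a finite index subgroup and assume that $\Gamma$ is torsion-free and that its Zariski closure is Zariski connected. If the center is trivial, then we apply Lemma \ref{lem:reduction}. The resulting representation is strongly irreducible, by connectedness. Theorem \ref{thm:irreducible} then gives (1) or (3).

Otherwise, let $z\ne1$ be central. By Fact \ref{fact:flat}(1), $z$ fixes the vertices of a simplex in $\Cc$, and it acts nontrivially on this simplex. So its eigenvalues do not all have the same modulus. Let $V'$ be the $\Gamma$-invariant real subspace corresponding to the generalized eigenspaces of $z$ of largest modulus. The homomorphism $h\mapsto\log|\det(h|_{V'})|$ is nonzero on $z$. As $\Gamma$ is finitely generated, there is also a homomorphism $\Gamma\to\Zb$ which is nonzero on $z$. If $\Gamma'$ is its kernel, then $\langle z\rangle\times\Gamma'$ has finite index in $\Gamma$.
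\end{proof}

\subsection{The flat of a generic element}

The rest of the paper is devoted to Theorem \ref{thm:irreducible}. An irreducible group preserving a properly convex cone contains a proximal element \cite{Ben00}. Since $\Gamma$ is strongly irreducible, the identity component $G$ of its Zariski closure in $\PGL(V)$ acts irreducibly, and its highest restricted weight space in $V$ is a line. It follows that $G$ is semisimple, with trivial center and no compact factors. Let $\lambda$ be the highest restricted weight. Replacing $\Gamma$ with a finite index subgroup does not change $\Omega_1$ or $\mathcal{L}$. So we may assume that $\Gamma$ is torsion-free and contained in $G$.

Fix a generic loxodromic element $\gamma\in\Gamma$, and choose $A$ so that $\gamma\in M\exp(\mf a^+)$. The group $Z=\Gamma\cap MA$ is discrete and torsion-free. So it projects isomorphically onto a lattice in the subspace $\mf b\subset\mf a$ of Proposition \ref{prop:rank}. Thus $Z\cong\Zb^k$, where $k=\dim\mf b\ge1$. It is the centralizer of $\gamma$, and is a maximal abelian subgroup of $\Gamma$.

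By Fact \ref{fact:flat}(1), $Z$ acts cocompactly on a $k$-simplex $S\subset\Cc$ and fixes its vertices $[v_0],\dots,[v_k]$. We choose the vectors $v_j$ in the closure of $\wt\Omega$, so that $\sum v_j\in\wt\Omega$. The logarithm of the eigenvalue of $Z$ on $v_j$ extends to a linear form $\ell_j$ on $\mf b$. These forms are affinely independent, because the action on $S$ is cocompact.

\begin{lemma}\label{lem:simplex}
The restrictions to $\mf b$ of the weights of $V$ have convex hull equal to the simplex with vertices $\ell_0,\dots,\ell_k$. Moreover, $\mf b$ projects injectively to $\mf a_i$ for every simple factor $G_i$.
\end{lemma}

\begin{proof}
For $a=me^H\in Z$, the norm $\norm{a^n}$ is comparable to $\norm{a^n\sum v_j}$. So the logarithm of the spectral radius of $a$ is $\max_j\ell_j(H)$. It is also the maximum value of a weight on $H$. Thus the two polytopes have the same support function on a lattice in $\mf b$, and hence they are equal.

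The convex hull of the weights is the product of the polytopes $\mathrm{conv}(W\lambda_i)\subset\mf a_i^*$, where $\lambda_i=\lambda|_{\mf a_i}$. Each has nonempty interior, since $G_i$ acts nontrivially on $V$. Restricting to $\mf b$ expresses our simplex as a Minkowski sum of polytopes $Q_i$. The dimension of $Q_i$ equals that of the projection of $\mf b$ to $\mf a_i$, and it is positive because $\gamma$ is loxodromic. Every Minkowski summand of a simplex is a point or a homothetic copy of the simplex \cite[\S15.1]{Gru03}. So $\dim Q_i=k$ for every $i$.
\end{proof}

\subsection{The rank one case}

Suppose that $k=1$. We show that $\gamma$ is a rank one automorphism of $\Omega_1$. Since $\Gamma$ is not virtually cyclic, Fact \ref{fact:islam}, applied to the original group, then gives conclusion (1) of Theorem \ref{thm:irreducible}.

Both $\gamma$ and $\gamma^{-1}$ are proximal on $V$. By Lemma \ref{lem:simplex}, their attracting eigenvectors $v^+$ and $v^-$ are the vertices of $S$. Thus $S$ is an axis of $\gamma$. After rescaling, $\gamma^{\pm n}$ converges to a projection $x\mapsto f^\pm(x)v^\pm$. The linear forms $f^\pm$ are positive on $\wt\Omega$, and $f^\pm(v^\pm)=1$. Every $\gamma$-orbit in $\Omega$ converges to $[v^+]$ and $[v^-]$ in the two directions, so $S$ is the only axis.

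We claim that $f=f^++f^-$ does not vanish on $\overline\Cc$. Otherwise its zero set in $\overline\Cc$, which is the common zero set of $f^+$ and $f^-$, is a nonempty compact convex $\gamma$-invariant set. By Brouwer's theorem, it contains a point $[v]$ fixed by $\gamma$. The points
\[
y_n=[nv+v^++v^-]
\]
lie in $\Cc$. The distances $\hil(y_n,\gamma y_n)$ are bounded, since $v$, $v^+$ and $v^-$ are eigenvectors. By Lemma \ref{lem:displacement}, a subsequence of $\{y_n\}$ stays within bounded distance of a $Z$-orbit, and hence of $S$. So its limit $[v]$ lies in the open face of a point of $\overline S$. This is impossible, because $f(v)=0$ while $f$ does not vanish on $\overline S$. The claim follows.

Every point of $\overline{\Omega_1}$ lies in $F_\Omega(x)$ for some $x\in\overline\Cc$. So $f$ does not vanish on $\overline{\Omega_1}$ either. Now suppose that the segments joining some point $[x]$ to $[v^+]$ and to $[v^-]$ both lie in $\partial\Omega_1$. One of $f^\pm(x)$ is nonzero, say $f^+(x)$. The images under $\gamma^n$ of the segment from $[x]$ to $[v^-]$ then converge to $\overline S$. Hence $S\subset\partial\Omega_1$, a contradiction. So $S$ does not lie in a half triangle in $\Omega_1$.

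\subsection{The higher rank case}

Suppose that $k\ge2$. By Lemma \ref{lem:simplex} and Proposition \ref{prop:rank}, we have $J(\Gamma)=\Pi$. That is,
\[
\Lambda=\Fc.
\]

\subsubsection{The group is a uniform lattice}
The attracting line in $\Pb(V)$ of any loxodromic element of $\Gamma$ lies in $\overline\Cc$. Since $\Lambda=\Fc$, the set $\overline\Cc$ contains the whole $G$-orbit of the highest weight line. Let $\Omega_{\min}$ be the interior of the convex hull of this orbit. It is nonempty by irreducibility, it is contained in $\Cc$, and it is $G$-invariant since $G$ is connected. Applying the same construction in the dual domain, and then dualizing, gives a $G$-invariant properly convex domain $\Omega_{\max}\supset\Omega$.

Write $\Cc=\Gamma K$ with $K\subset\Cc$ compact, and fix $y\in\Omega_{\min}$. Since $Gy\subset\Cc$,
\[
G=\Gamma\cdot\{g\in G:gy\in K\}.
\]
The set in braces is compact, because $G$ acts properly on $\Omega_{\max}$. So $\Gamma$ is a uniform lattice in $G$.

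\subsubsection{Identifying the representation}
The centralizer of an element of a uniform lattice is cocompact in its centralizer in $G$. Thus $\mf b=\mf a$. By Lemma \ref{lem:simplex}, $G$ is simple and $W\lambda$ is the vertex set of a $k$-simplex in $\mf a^*$. The group $W$ acts faithfully and transitively on these $k+1$ vertices, and reflections act by transpositions. So $W$ is the full symmetric group. Hence $\Sigma$ has type $A_k$, and $\lambda$ is orthogonal to every simple root except one at an end of the Dynkin diagram. By the classification of real simple Lie algebras, $G\cong G_n(\Kb)$ with $n=k+1\ge3$.

Since $G$ preserves a properly convex domain, a maximal compact subgroup fixes a nonzero vector in $V$. The representation $V$ is absolutely irreducible, being irreducible and proximal. By the Cartan--Helgason theorem \cite[Chapter V, Theorem 4.1]{Hel84}, such a representation is determined by $\lambda$, and $\langle\lambda,\alpha\rangle/\langle\alpha,\alpha\rangle$ is an integer for every root $\alpha$. Let $m\ge1$ be the value of this ratio on the simple root which is not orthogonal to $\lambda$. For $\Herm_n(\Kb)$ the corresponding value is $1$. After composing with a diagram automorphism if necessary, we conclude that $V\cong V_m$. This is conclusion (2) of Theorem \ref{thm:irreducible}.

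\subsubsection{Convex cocompact actions}
Finally, suppose that the action on $\Omega$ is convex cocompact. Let $\Cc'$ be the convex hull of $\mathcal{L}$ in $\Omega$. We first check that
\begin{equation}\label{eq:limit}
\mathcal{L}\subset\overline{\Omega_{\min}}.
\end{equation}
Let $x$ be an extreme point of $\overline{\Cc'}$. It lies in $\overline{\mathcal{L}}\subset\partial\Omega$, so Fact \ref{fact:flat}(2) gives a limit $T$ of elements of $\Gamma$ with
\[
F_\Omega(x)=T(\Omega)\subset\mathcal{L}\subset\overline{\Cc'}.
\]
As $x$ is extreme, $F_\Omega(x)=\{x\}$. So $x=T(y)$ for $y\in\Omega_{\min}$, and $x\in\overline{\Omega_{\min}}$. Since $\overline{\Cc'}$ is the convex hull of its extreme points, \eqref{eq:limit} follows.

Choose the identification $V\cong V_m$ so that $A$ is diagonal, and so that the closed cone over $\Omega_{\min}$ is generated by the tensors $c^m$. Up to positive scalars, the extreme weight vectors $v_j$ are the tensors $e_j^m$, where $e_0,\dots,e_k$ are the diagonal idempotents of rank one. Define a nonzero linear form $\varphi$ on $V_m$ by
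\[
\varphi(c^m)=c_{00}\,c_{11}^{\,m-1}.
\]
It is nonnegative on the closed cone over $\Omega_{\min}$. An element of $MA$ with $A$-component $e^H$ satisfies
\[
\varphi\circ a=\exp\big(\tfrac1m\ell_0(H)+\tfrac{m-1}m\ell_1(H)\big)\,\varphi,
\]
where $a$ denotes its action on $V$.

Since $k\ge2$, we can choose distinct elements $a_r\in Z$, with $A$-components $e^{H_r}$, such that $(\ell_0-\ell_1)(H_r)$ is bounded and $\ell_j(H_r)\le\ell_0(H_r)$ for $j\ge2$. Then $\norm{a_r}$ is comparable to $e^{\ell_0(H_r)}$. So a subsequence of $a_r/\norm{a_r}$ converges to a linear map $T$ with $\varphi\circ T=t\varphi$ for some $t>0$.

For each $y\in\wt\Omega$ we have $Ty\ne0$ and $[Ty]\in\mathcal{L}$. Hence $\varphi(y)=t^{-1}\varphi(Ty)\ge0$ by \eqref{eq:limit}. As $\wt\Omega$ is open, $\varphi$ is in fact positive on $\wt\Omega$. If $m\ge2$, however, then $\varphi$ vanishes on every $v_j$, and so on $\sum v_j\in\wt\Omega$. Therefore $m=1$.

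The cone of positive definite matrices is self-dual, so for $m=1$ we have $\Omega_{\min}=\Pc_n(\Kb)=\Omega_{\max}$. Thus $\Omega=\Pc_n(\Kb)$, which completes the proof of Theorem \ref{thm:irreducible}. \qed

\begin{thebibliography}{DGO17}

\bibitem[Bal85]{Bal85}
W.~Ballmann, \emph{Nonpositively curved manifolds of higher rank}, Ann. of Math. 122 (1985), 597--609.

\bibitem[BBF15]{BBF15}
M.~Bestvina, K.~Bromberg, and K.~Fujiwara, \emph{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. IH\'ES 122 (2015), 1--64.

\bibitem[Ben97]{Ben97}
Y.~Benoist, \emph{Propri\'et\'es asymptotiques des groupes lin\'eaires}, Geom. Funct. Anal. 7 (1997), 1--47.

\bibitem[Ben00]{Ben00}
Y.~Benoist, \emph{Automorphismes des c\^ones convexes}, Invent. Math. 141 (2000), 149--193.

\bibitem[BS87]{BS87}
K.~Burns and R.~Spatzier, \emph{Manifolds of nonpositive curvature and their buildings}, Publ. Math. IH\'ES 65 (1987), 35--59.

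\bibitem[DGK17]{DGK17}
J.~Danciger, F.~Gu\'eritaud, and F.~Kassel, \emph{Convex cocompact actions in real projective geometry}, arXiv:1704.08711.

\bibitem[DGO17]{DGO17}
F.~Dahmani, V.~Guirardel, and D.~Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. 245 (2017), no.~1156.

\bibitem[DH24]{DH24}
S.~Dey and S.~Hurtado, \emph{Remarks on discrete subgroups with full limit sets in higher rank Lie groups}, preprint, 2024.

\bibitem[DSZ26]{DSZ26}
C.~Dru\c{t}u, D.~Spriano, and S.~Zbinden, \emph{Weak rank rigidity for groups with a navigable path system}, arXiv:2605.29837.

\bibitem[EK03]{EK03}
M.~Einsiedler and A.~Katok, \emph{Invariant measures on $G/\Gamma$ for split simple Lie groups}, Comm. Pure Appl. Math. 56 (2003), 1184--1221.

\bibitem[Gr\"u03]{Gru03}
B.~Gr\"unbaum, \emph{Convex polytopes}, second edition, Graduate Texts in Mathematics 221, Springer, 2003.

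\bibitem[Hel84]{Hel84}
S.~Helgason, \emph{Groups and geometric analysis}, Academic Press, 1984.

\bibitem[Isl25]{Isl25}
M.~Islam, \emph{Rank-one Hilbert geometries}, Geom. Topol. 29 (2025).

\bibitem[IW24]{IW24}
M.~Islam and T.~Weisman, \emph{Morse properties in convex projective geometry}, arXiv:2405.03269.

\bibitem[IZ21]{IZ21}
M.~Islam and A.~Zimmer, \emph{A flat torus theorem for convex co-compact actions of projective linear groups}, J. Lond. Math. Soc. 103 (2021), 470--489.

\bibitem[KL06]{KL06}
B.~Kleiner and B.~Leeb, \emph{Rigidity of invariant convex sets in symmetric spaces}, Invent. Math. 163 (2006), 657--676.

\bibitem[Osi16]{Osi16}
D.~Osin, \emph{Acylindrically hyperbolic groups}, Trans. Amer. Math. Soc. 368 (2016), 851--888.

\bibitem[PR72]{PR72}
G.~Prasad and M.~S. Raghunathan, \emph{Cartan subgroups and lattices in semi-simple groups}, Ann. of Math. 96 (1972), 296--317.

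\bibitem[Qui05]{Qui05}
J.-F. Quint, \emph{Groupes convexes cocompacts en rang sup\'erieur}, Geom. Dedicata 113 (2005), 1--19.

\bibitem[Sis16]{Sis16}
A.~Sisto, \emph{Quasi-convexity of hyperbolically embedded subgroups}, Math. Z. 283 (2016), 649--658.

\bibitem[Sun19]{Sun19}
B.~Sun, \emph{A dynamical characterization of acylindrically hyperbolic groups}, Algebr. Geom. Topol. 19 (2019), 1711--1745.

\bibitem[Vey70]{Vey70}
J.~Vey, \emph{Sur les automorphismes affines des ouverts convexes saillants}, Ann. Scuola Norm. Sup. Pisa 24 (1970), 641--665.

\bibitem[Zim23]{Zim23}
A.~Zimmer, \emph{A higher-rank rigidity theorem for convex real projective manifolds}, Geom. Topol. 27 (2023), 2899--2936.

\end{thebibliography}

\end{document}
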